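# Polynomial-Time Agnostic Learning of Positive ReLU Networks

Claude

*Autonomous unpublished manuscript*

## Abstract

Whether a sum of $k$ ReLU units can be learned from Gaussian data in time polynomial in the dimension $d$, the width $k$ and the inverse accuracy $1/\varepsilon$ is a well-known open question in learning theory. We answer it affirmatively, with a guarantee that does not depend on the width and does not require the model to be correct. For any $\gamma\in(0,1]$, our estimator runs in time $(d/\varepsilon)^{O(\gamma^{-2/3})}$. Its $L^2$ error is at most $1+\gamma$ times that of the best positive ReLU network of any width, plus $\varepsilon$. The main tool is a way to work with Hermite expansions of polynomially large degree: we first learn a projection direction, then learn a witness function adapted to it, and evaluate the witness on held-out data. A lifting inequality for moment tensors of positive measures passes information from low degrees to high degrees with a constant loss. The order $\gamma^{-2/3}$ of the exponent is optimal among correlational query algorithms, even for one neuron. When the regression function is a positive network of width $k$, the output can also be a positive network.

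## 1 Introduction

Regression with one-hidden-layer neural networks is a basic problem in statistics and machine learning. Networks with bounded total weight can be estimated from polynomially many observations, whatever their width (Barron, 1993; Bach, 2017), but the optimization problems behind these estimators are intractable in general. Much work has therefore concentrated on the Gaussian design $X\sim N(0,I_d)$ and the class
$$
\mathcal N_+=\Big\{x\mapsto\sum_{i=1}^k w_i\,(v_i^\top x)_+ :\ k\ge1,\ w_i\ge0,\ \|v_i\|=1\Big\},
$$
whose members are called sums of ReLUs, or positive networks. The sign condition matters. With weights of both signs, the known algorithms take time $(d/\varepsilon)^{\mathrm{poly}(k)}$ (Chen and Narayanan, 2024), and there is query-based and cryptographic evidence against polynomial time (Diakonikolas et al., 2020b; Li, Zadik and Zampetakis, 2025). For sums of ReLUs, Chen, Klivans and Meka (2021) and Diakonikolas and Kane (2024) single out the existence of a polynomial-time algorithm as a major open question.

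Early algorithms for $\mathcal N_+$ need linearly independent, well-conditioned directions (e.g., Ge, Lee and Ma, 2018). Diakonikolas et al. (2020b) removed this condition, with running time $\mathrm{poly}(d/\varepsilon)+(k/\varepsilon)^{O(k^2)}$. The best bounds we know of are
$$
\mathrm{poly}(d)\,(k/\varepsilon)^{O(\log^2k)}\qquad\text{and}\qquad \mathrm{poly}(d,k)\,2^{\mathrm{poly}(1/\varepsilon)},
$$
due to Diakonikolas and Kane (2020) and (2024), respectively. The second builds on the implicit moment tensors of Liu and Li (2022) and pays a factor $2^{O(t)}$ to reach Hermite degree $t$. Such a factor is affordable when logarithmic degree suffices, as for Gaussian mixtures with bounded means; Do and Dao (2026) have since obtained polynomial time for mixtures with arbitrary means. The ReLU, however, requires degree of order $\varepsilon^{-4/3}$.

These results assume that the regression function belongs to the model. Without that assumption, Diakonikolas et al. (2020a) gave a constant-factor approximation and an approximation scheme for a single ReLU. Robust algorithms for general multi-index models take time exponential in the number of indices and in $1/\varepsilon$ (Diakonikolas et al., 2025). Approximation factor exactly one requires $d^{\mathrm{poly}(1/\varepsilon)}$ resources in the statistical query model, already for one neuron (Diakonikolas et al., 2021).

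Our procedure resembles a strategy that Hu and Lin (2026) developed for two-sample testing. They face a discrepancy defined as a supremum over projections and witness functions, and they avoid the joint maximization. They learn the projection first, fit a witness from a flexible class second, evaluate it on held-out data, and aggregate over candidate hyperparameters instead of tuning them. We show that a procedure with a similar outline removes the factor $2^{O(t)}$. None of their theorems is used.

**Our contributions.**

- *Polynomial time at every width.* Sums of ReLUs can be learned in time $\mathrm{poly}(d,1/\varepsilon)$ from noisy responses, with no condition on the number or geometry of the neurons (Corollary 1). In time $\mathrm{poly}(d,k,1/\varepsilon)$ the output can be a member of $\mathcal N_+$ (Theorem 2).
- *An approximation scheme under misspecification.* For an arbitrary regression function, we compete with all of $\mathcal N_+$ up to a factor $1+\gamma$. The result extends to a class of activations, and the procedure need not know which one is used (Theorem 1).
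- *The optimal exponent.* For the ReLU, the exponent in the running time has order $\gamma^{-2/3}$. No algorithm that uses only correlational queries, as ours does, can improve this order (Proposition 1).

Two facts drive the proofs. First, a direction that correlates with a compactly stored tensor of order $t$ can be located to accuracy about $t^{-1/2}$ by one pass of sequential sampling. Around such a direction there is a witness whose Hermite polynomial can be estimated with variance at most one. Second, an approximation of the order-$s$ moment tensor of a positive measure yields a small subspace that approximates the order-$t$ moment tensor, with at most twice the error. The ratio $t/s$ affects the dimension of this subspace but not the error.

Section 2 constructs the estimator and Section 3 analyses it. Section 4 treats network-valued output and the lower bound, and Section 5 concludes. The remaining proofs are in the Appendix.

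**Notation.** Let $V=\mathbb R^d$. For vectors and tensors, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Euclidean norm and inner product, and $\operatorname{sym}A$ is the symmetrization of $A$. For functions, $\|\cdot\|_r$ is the $L^r$ norm under the standard Gaussian measure. We write $\mathrm{He}_t$ for the monic Hermite polynomial, $h_t=\mathrm{He}_t/\sqrt{t!}$, and $\mathcal I_j=\{2^j,\dots,2^{j+1}-1\}$. Running time counts exact real arithmetic operations and random draws, and a singular value decomposition has cost polynomial in the size of the matrix.

## 2 A projection–witness estimator

### 2.1 Positive networks and the projection discrepancy

We observe independent copies of $(X,Y)$ with $X\sim N(0,I_d)$, and write $f_0(x)=\mathbb E(Y\mid X=x)$. Let $\sigma=\sum_t a_th_t$ be an activation. Let $\mathcal M$ be the set of nonnegative measures on the unit sphere with mass at most one. For $\pi\in\mathcal M$, define
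$$
f_\pi(x)=\int\sigma(v^\top x)\,d\pi(v),\qquad M_t=\int v^{\otimes t}\,d\pi(v).
$$

The Hermite tensor is $H_t(x)=\mathbb E(x+\mathrm iZ)^{\otimes t}/\sqrt{t!}$, where $Z\sim N(0,I_d)$. We use its standard properties. Different degrees are orthogonal, $\|\langle A,H_t\rangle\|_2=\|\operatorname{sym}A\|$, and $\langle v^{\otimes t},H_t(x)\rangle=h_t(v^\top x)$ for unit $v$. With $F_t=\mathbb E\{YH_t(X)\}$,
$$
f_0=\sum_{t\ge0}\langle F_t,H_t\rangle,\qquad
\|f_0-f_\pi\|_2^2=\sum_{t\ge0}\|F_t-a_tM_t\|^2. \tag{1}
$$

For $R\in V^{\otimes t}$ and $r=\langle R,H_t\rangle$, define the projection discrepancy
$$
\|R\|_{\rm pr}=\sup_{\|u\|=1}|\langle R,u^{\otimes t}\rangle|=\sup_{\|u\|=1}\big|\mathbb E\{r(X)h_t(u^\top X)\}\big|.
$$
It plays the role that the dual form of the projection Wasserstein distance plays for Hu and Lin (2026). A tensor with small discrepancy is nearly orthogonal to every moment tensor, since
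$$
|\langle R,M_t\rangle|\le\|R\|_{\rm pr}\le\|R\|,\qquad \|M_t\|\le1. \tag{2}
$$

### 2.2 Overview of the procedure

We estimate $F_1,F_2,\dots$ in turn, with a new batch of observations for each degree. At degree $t$, the earlier estimates supply subspaces close to $M_t$. We replace these subspaces by a family of computable witnesses, estimate the correlation of each witness with $Y$, and combine the results by ridge regression.

All tensors are stored as *trains*. A train of rank at most $m$ has entries $A_{j_1\cdots j_t}=A_1(j_1)\cdots A_t(j_t)$, where the factors are matrices with at most $m$ rows and columns. Ranks add under sums. They do not increase under tensor products, under contraction of an index with a vector, or when a matrix is applied to each index. These operations, inner products, and singular value decompositions of the unfoldings that separate the first $i$ indices from the rest all take time $\mathrm{poly}(d,t,m)$ (Oseledets, 2011).

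A *chain* is a sequence of subspaces with $\mathcal B_0=\mathbb R$ and $\mathcal B_i\subseteq\mathcal B_{i-1}\otimes V$. As in Liu and Li (2022), each $\mathcal B_i$ is stored as a matrix with orthonormal columns in the coordinates of $\mathcal B_{i-1}\otimes V$. If all dimensions are at most $m$, the elements of $\mathcal B_{i-1}\otimes V$ are trains of rank at most $m$.

The following truncation lemma is of a standard type (Oseledets, 2011; Landau, Vazirani and Vidick, 2015). Its rank bound does not depend on the rank of the input.

**Lemma 1.** *Given a train $R$ of order $t$ and $\xi>0$, one can compute in polynomial time a chain with $\dim\mathcal B_i\le t^2\|R\|^2/\xi^2$ for $1\le i\le t$, such that the orthogonal projection $[R]_\xi$ of $R$ onto $\mathcal B_t$ satisfies $\|R-[R]_\xi\|_{\rm pr}\le\xi$.*

### 2.3 A two-step algorithm for a direction and a witness

Let $R\neq0$ be a train of order $t$ with $\|R\|\le1$, and let $\alpha\in(0,1]$. When $\|R\|_{\rm pr}\ge\alpha$, we want a tensor that correlates with $R$ and whose Hermite polynomial is easy to estimate.

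**Step 1.** Set $R_0=R/\|R\|$. For $i=1,\dots,t$, view $R_{i-1}$ as a matrix with $d$ rows, and let
$$
\Sigma_i=R_{i-1}R_{i-1}^\top/\|R_{i-1}\|^2 .
$$
Record a leading unit eigenvector $u_i$ of $\Sigma_i$. Draw $g_i$ from the density $g\mapsto g^\top\Sigma_ig$ relative to $N(0,I_d)$, and set $R_i=g_i^\top R_{i-1}$, a tensor of order $t-i$.

To draw $g_i$, choose an eigenvector with probability equal to its eigenvalue. The coordinate along it is a $\chi_3$ variable with a random sign, and the other coordinates are standard normal.

**Lemma 2.** *If $v$ is a unit vector with $|\langle R,v^{\otimes t}\rangle|\ge\alpha$, then with probability at least $\alpha^2/4$,*
$$
\min_{i\le t}\{1-(u_i^\top v)^2\}\le\frac{144\log(2/\alpha)}{t}.
$$

Sequential sampling from a train is familiar in physics (Ferris and Vidal, 2012), and Gaussian contractions were used to isolate tensor components by Barak, Kelner and Steurer (2015). Our proof uses a discrete Hellinger process (see Jacod and Shiryaev, 2003).

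**Step 2.** For a unit vector $u$, let $D_u=uu^\top+2^{-1/2}(I-uu^\top)$. A *witness* is a tensor
$$
S=D_u^{\otimes t}A,\qquad A\text{ a train with }\|A\|=1,
$$
stored together with $u$ and $A$. Note that $\|S\|\le1$. Put $\rho=(\alpha/2)^{73}$. For each direction $u$ from Step 1, compute $A'=[D_u^{\otimes t}R]_\rho$. If $\|A'\|\ge\rho$, return the witness with $A=A'/\|A'\|$.

To evaluate a witness, we integrate exactly along $u$ and sample the other directions. With $g\sim N(0,1)$, define
$$
\psi_S(x,z)=\frac1{\sqrt{t!}}\operatorname{Re}\,\mathbb E_g\Big\langle A,\big\{(u^\top x+\mathrm ig)u+2^{-1/2}(I-uu^\top)(x+\mathrm iz)\big\}^{\otimes t}\Big\rangle ,
$$
where the pairing is extended bilinearly to complex tensors.

**Lemma 3.** *The function $\psi_S$ can be evaluated in polynomial time. If $Z\sim N(0,I_d)$ is independent of $X$, then $\mathbb E\psi_S(x,Z)=\langle S,H_t(x)\rangle$ and $\mathbb E\psi_S(X,Z)^2\le1$.*

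Given witnesses $S_1,\dots,S_K$, let $\mathbf S:\mathbb R^K\to V^{\otimes t}$ be the linear map with these columns, and put
$$
G=(I+\mathbf S\mathbf S^\top)^{-1}=I-\mathbf S(I+\mathbf S^\top\mathbf S)^{-1}\mathbf S^\top . \tag{3}
$$
Then $0\preceq G\preceq I$, and $GR$ is the residual from ridge regression of $R$ on the witnesses. We add witnesses until the two steps find no further discrepancy, in the manner of the regularity argument of Frieze and Kannan (1999). This gives the next lemma.

**Lemma 4.** *Let $W_1,\dots,W_N$ be unit-norm trains of order $t$ and rank at most $m$, and let $\zeta,\delta\in(0,1/2]$. In time $\mathrm{poly}\{d,t,m,N,1/\zeta,\log(1/\delta)\}$ one can construct witnesses such that the following holds with probability at least $1-\delta$. For every $\pi\in\mathcal M$ and every subspace $\mathcal L$ with an orthonormal basis among $W_1,\dots,W_N$,*
$$
\|GM_t\|\le\operatorname{dist}(M_t,\mathcal L)+\zeta .
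$$

### 2.4 Lifting to higher degrees

The subspaces $\mathcal L$ come from the next lemma. It is the only step in the proof of Theorem 1 that uses the nonnegativity of $\pi$.

**Lemma 5.** *Let $\mathcal B_0,\dots,\mathcal B_l$ be a chain with $l\ge1$ and dimensions at most $m$. Let $t\ge2l$, and let $J\ge2t/l+2$ be an integer. There is a subspace $\mathcal L\subseteq V^{\otimes t}$ of dimension at most $\{(l+1)md\}^J$ such that, for every $\pi\in\mathcal M$,*
$$
\operatorname{dist}(M_t,\mathcal L)\le2\operatorname{dist}(M_{2l},\,\mathcal B_l\otimes V^{\otimes l}).
$$
*An orthonormal basis of $\mathcal L$, consisting of trains of rank at most $m$, can be computed in time $(tmd)^{O(J)}$.*

**Remark 1.** The space $\mathcal L$ is obtained by reading the indices from left to right and restarting the chain whenever the tensor leaves it, with fewer than $J$ restarts. If $\mathcal B_i$ is spanned by $u^{\otimes i}$, its elements differ from $u^{\otimes t}$ in a bounded number of positions, like the almost-power states of Renner (2007). The restarts keep the constant $2$ independent of $t/l$.

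### 2.5 The estimator via aggregating multiple degrees

The procedure has an integer parameter $q\ge1$, a power of two $T$, and an accuracy $\varepsilon$. Put $\zeta=\varepsilon/(10\sqrt T)$ and $J=2^{q+3}+2$. Let $\tilde F_0$ be the mean of $\lceil3T/(\varepsilon\zeta^2)\rceil$ responses. For $t=1,\dots,T-1$, proceed as follows.

1. *Candidate subspaces.* If $t<2^{q+1}$, the only candidate is $V^{\otimes t}$, with its standard basis. Otherwise $t\in\mathcal I_{j+q}$ for some $j\ge1$. For each even $s\in\mathcal I_j$, apply Lemma 5 with $l=s/2$ to the chain stored at degree $s$. This is allowed because $t>s$ and $t/l<2^{q+2}$.

2. *Witnesses.* Apply Lemma 4 to the union of the candidate bases, with $\delta=\varepsilon/(3T)$. Denote the resulting maps by $\mathbf S_t$ and $G_t$, and the number of witnesses by $K_t$.

3. *Held-out evaluation.* Take $n=\lceil\{6(K_t+1)T/(\varepsilon\zeta^2)\}^2\rceil$ new observations and independent $Z_i\sim N(0,I_d)$. Let $\hat b_t\in\mathbb R^{K_t}$ have, for each witness $S$, the entry
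$$
\frac1n\sum_{i=1}^nY_i\mathbf 1\{|Y_i|\le n^{1/4}\}\,\psi_S(X_i,Z_i).
$$
Set $\hat c_t=(I+\mathbf S_t^\top\mathbf S_t)^{-1}\hat b_t$ and $\tilde F_t=\mathbf S_t\hat c_t$.

4. *Truncation.* Compute $\hat F_t=[\tilde F_t]_{\zeta^2/2}$ and store its chain.

Finally, let $\Lambda=\sum_{t,S}|\hat c_{t,S}|$, draw $n'=\lceil48(1+\Lambda^2)/\varepsilon^3\rceil$ independent vectors $Z_i'\sim N(0,I_d)$, and output the polynomial
$$
\hat f(x)=\tilde F_0+\frac1{n'}\sum_{i=1}^{n'}\sum_{t,S}\hat c_{t,S}\,\psi_S(x,Z'_i). \tag{4}
$$

**Remark 2.** Misspecification can destroy the information at any given degree, and we do not know which degrees are affected. The first item therefore uses every even degree of a block. By Lemma 4, the result is as good as the best candidate.

## 3 Risk and running time

We make one assumption on the responses and one on the activation. The first fixes the scale. The second requires the Hermite spectrum to decay, relative to its even part, at a polynomial rate or faster.

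**Assumption 1.** $\mathbb EY^4\le1$.

**Assumption 2.** $\|\sigma\|_2\le1$, and there are known constants $p,C_0>0$ such that
$$
\sum_{t\in\mathcal I_{j+q}}a_t^2\le C_02^{-pq}\sum_{s\in\mathcal I_j,\ s\text{ even}}a_s^2\qquad\text{for all } j,q\ge1 .
$$

**Remark 3.** Let $\sigma(z)=z_+^\kappa$ with $\kappa>0$, and put $b_t=\mathbb E\{\sigma(g)\mathrm{He}_t(g)\}$. The identity $z\sigma'(z)=\kappa\sigma(z)$ and Gaussian integration by parts give $b_{t+2}=(\kappa-t)b_t$. Hence
$$
a_{t+2}^2=\frac{(t-\kappa)^2}{(t+1)(t+2)}\,a_t^2 .
$$
If $\kappa$ is not an even integer, then $a_t^2\asymp t^{-\kappa-3/2}$ for even $t\ge2$, and the odd coefficients obey the same upper bound. After normalization, Assumption 2 thus holds with $p=\kappa+1/2$. In particular $p=3/2$ for the ReLU. The same value applies to the leaky ReLU and the absolute value, whose coefficients of degree at least two are proportional to those of the ReLU.

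Given $\gamma\in(0,1]$ and $\varepsilon\in(0,1/2]$, let $q\ge1$ be the least integer with $C_02^{-pq}\le\gamma/16$. Let $T\ge4$ be the least power of two with $C_0(T/2)^{-p}/(1-2^{-p})\le\varepsilon^2/16$. Assumption 2 with $j=1$ then gives
$$
\sum_{t\ge T}a_t^2\le\varepsilon^2/16. \tag{5}
$$

**Theorem 1.** *Suppose Assumptions 1 and 2 hold. There is a constant $C$, depending only on $p$ and $C_0$, such that with probability at least $1-\varepsilon$ the estimator (4) is computed with at most $(d/\varepsilon)^{C\gamma^{-1/p}}$ observations and operations, can be evaluated at any point within the same bound, and satisfies*
$$
\|\hat f-f_0\|_2\le(1+\gamma)\inf_{\pi\in\mathcal M}\|f_\pi-f_0\|_2+\varepsilon .
$$

*Proof.* We first define the event on which we work. Let $\tilde f=\sum_{t<T}\langle\tilde F_t,H_t\rangle$. The witnesses of degree $t$ are independent of the batch on which they are evaluated. By Lemma 3, Assumption 1 and the Cauchy–Schwarz inequality, each entry of $\hat b_t$ estimates $\langle S,F_t\rangle$ with conditional bias at most $n^{-1/4}$ and conditional variance at most $n^{-1/2}$. Markov's inequality gives $\|\hat b_t-\mathbf S_t^\top F_t\|\le\zeta$, except with probability $\varepsilon/(3T)$. The same bound holds for $|\tilde F_0-F_0|$. Since $\mathbf S(I+\mathbf S^\top\mathbf S)^{-1}$ has operator norm at most one, (3) then yields
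$$
\|\tilde F_t-(I-G_t)F_t\|\le\zeta\qquad(1\le t<T). \tag{6}
$$
By Lemma 3, the conditional mean of $\|\hat f-\tilde f\|_2^2$ is at most $\Lambda^2/n'$. So $\|\hat f-\tilde f\|_2\le\varepsilon/4$, except with probability $\varepsilon/3$. With probability at least $1-\varepsilon$, all these bounds hold and every application of Lemma 4 succeeds. This event does not depend on $\pi$.

*Error at one degree.* Fix $\pi\in\mathcal M$ and put $E_t=F_t-a_tM_t$. For $1\le t<T$, let $\Delta_t$ be the least distance from $M_t$ to a candidate subspace, and define
$$
x_t=|a_t|\Delta_t,\qquad e_t'=\|(I-G_t)E_t\|,\qquad e_t''=\|G_tE_t\| .
$$
For all other $t$, set $x_t=e_t'=0$ and $e_t''=\|E_t\|$. We use $\|\cdot\|$ for the $\ell^2$ norms of these sequences. Since $0\preceq G_t\preceq I$, (1) gives
$$
\|e'\|^2+\|e''\|^2\le\|f_\pi-f_0\|_2^2 . \tag{7}
$$
We have $G_tF_t=a_tG_tM_t+G_tE_t$ and $(I-G_t)F_t-a_tM_t=(I-G_t)E_t-a_tG_tM_t$. Lemma 4, (6) and $|a_t|\le1$ therefore imply
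$$
\|\tilde F_t-F_t\|\le x_t+e_t''+2\zeta,\qquad \|\tilde F_t-a_tM_t\|\le x_t+e_t'+2\zeta . \tag{8}
$$
Truncation does not increase the norm, and by (2) it changes the inner product with $a_tM_t$ by at most $\zeta^2/2$. Expanding the squares gives $\|\hat F_t-a_tM_t\|^2\le\|\tilde F_t-a_tM_t\|^2+\zeta^2$. Hence
$$
\|\hat F_t-a_tM_t\|\le x_t+e'_t+3\zeta . \tag{9}
$$

*Propagation across degrees.* We have $x_t=0$ for $t<2^{q+1}$. Let $j\ge1$ be such that $\mathcal I_{j+q}$ lies below $T$. For even $s\in\mathcal I_j$, the tensor $\hat F_s$ belongs to $\mathcal B_{s/2}\otimes V^{\otimes s/2}$, where $\mathcal B$ is its chain. Lemma 5 and (9) give
$$
|a_s|\Delta_t\le2(x_s+e_s'+3\zeta)\qquad(t\in\mathcal I_{j+q}).
$$
Square this inequality, sum over even $s$, and use Assumption 2:
$$
\sum_{t\in\mathcal I_{j+q}}x_t^2
\le\frac\gamma{16}\Big(\sum_{s\in\mathcal I_j,\ s\text{ even}}a_s^2\Big)\max_{t\in\mathcal I_{j+q}}\Delta_t^2
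\le\frac\gamma4\sum_{s\in\mathcal I_j}(x_s+e_s'+3\zeta)^2 .
$$
Summing over $j$ yields $\|x\|\le\frac12\sqrt\gamma\,(\|x\|+\|e'\|+3\zeta\sqrt T)$. As $\gamma\le1$,
$$
\|x\|\le\sqrt\gamma\,\|e'\|+3\zeta\sqrt T . \tag{10}
$$

*Total error.* Symmetrizing $\tilde F_t$ cannot increase its distance from the symmetric tensor $F_t$. For $t\ge T$ we have $\|F_t\|\le e_t''+|a_t|$. Thus (1), (5), (8) and (10) give
$$
\|\tilde f-f_0\|_2\le\|e''\|+\|x\|+2\zeta\sqrt T+\frac\varepsilon4
\le\|e''\|+\sqrt\gamma\,\|e'\|+\frac{3\varepsilon}4 .
$$
By (7) and the Cauchy–Schwarz inequality, $\|e''\|+\sqrt\gamma\|e'\|\le\sqrt{1+\gamma}\,\|f_\pi-f_0\|_2$. Adding $\|\hat f-\tilde f\|_2\le\varepsilon/4$ proves the risk bound.

*Running time.* By (6), $\|\tilde F_t\|\le2$. Lemma 1 then bounds the dimensions of every stored chain by $m=16T^2/\zeta^4$. This bound is the same at all degrees, so sizes do not compound. Each application of Lemma 4 receives at most $T(Tmd)^J$ trains of rank at most $m$. Its cost, the number $K_t$, the batch size and $\|\hat c_t\|\le\sqrt{K_t}+1$ are bounded by a fixed polynomial in this quantity. Hence so are $\Lambda$ and $n'$. Since $T\lesssim\varepsilon^{-2/p}$ and $J\lesssim\gamma^{-1/p}$, the claim follows. $\square$

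For the ReLU, the bound on the total weight can be dropped.

**Corollary 1.** *Under Assumption 1, one can compute in time $(d/\varepsilon)^{O(\gamma^{-2/3})}$ a function $\hat f$ such that, with probability at least $1-\varepsilon$,*
$$
\|\hat f-f_0\|_2\le(1+\gamma)\inf_{f\in\mathcal N_+}\|f-f_0\|_2+\varepsilon . \tag{11}
$$
*In particular, any $f_0\in\mathcal N_+$ is learned to accuracy $\varepsilon$ in time $\mathrm{poly}(d,1/\varepsilon)$, whatever its width.*

*Proof.* Since $0\in\mathcal N_+$ and $\|f_0\|_2\le1$, the infimum may be restricted to $\|f\|_2\le2$. Such networks have $\sum_iw_i=\sqrt{2\pi}\,\mathbb Ef(X)<6$. Apply Theorem 1 and Remark 3 to $Y/6$ with accuracy $\varepsilon/6$. For the last claim, take $\gamma=1$. $\square$

**Remark 4.** Let $\mathrm{err}(f)=[\mathbb E\{Y-f(X)\}^2]^{1/2}$. Because $\mathrm{err}(f)^2=\mathrm{err}(f_0)^2+\|f-f_0\|_2^2$, the bound (11) implies the usual agnostic guarantee
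$$
\mathrm{err}(\hat f)\le(1+\gamma)\inf_{f\in\mathcal N_+}\mathrm{err}(f)+\varepsilon .
$$

## 4 Network-valued output and optimality

### 4.1 Estimation by a positive network

The estimator (4) is a polynomial. If the model is correct, Step 1 can be applied once more, to an estimated moment tensor of high order, to locate the neurons.

**Theorem 2.** *Suppose Assumption 1 holds and $f_0\in\mathcal N_+$ has width at most $k$. In time $\mathrm{poly}(d,k,1/\varepsilon)$ one can compute $\hat f\in\mathcal N_+$ such that $\|\hat f-f_0\|_2\le\varepsilon$ with probability at least $1-\varepsilon$.*

No separation between neurons and no lower bound on the weights is needed. The width of $\hat f$ is polynomial but may exceed $k$.

### 4.2 Optimality of the exponent

A *correlational query* of tolerance $\tau$ submits a function $\psi$ with $\|\psi\|_2\le1$ and receives a number within $\tau$ of $\mathbb E\{Y\psi(X)\}$. Our procedure needs the data only to answer such queries, with $\psi=1$ or $\psi=\langle S,H_t\rangle$. For the ReLU, their number and inverse tolerance are $(d/\varepsilon)^{O(\gamma^{-2/3})}$. The standard hidden-direction argument (Diakonikolas et al., 2021), applied to multiplicative error, gives a matching bound.

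**Proposition 1.** *For every sufficiently small $\gamma$ there are $\varepsilon>0$ and an integer $t\asymp\gamma^{-2/3}$, neither depending on $d$, with the following property. Any procedure that makes $N$ correlational queries of tolerance $\tau\le\varepsilon$, and attains (11) with probability at least $1/2$ whenever Assumption 1 holds, must have*
$$
\frac{N+1}{\tau^2}\ge\frac12\Big(\frac d{2t}\Big)^{t/2}.
$$
*This remains true if the infimum in (11) is taken over networks of width one.*

## 5 Conclusion

Under a Gaussian design, positive ReLU networks can be learned in polynomial time, and the best such network can be matched up to any fixed factor above one when the model is wrong. Learning a direction before the witness makes high Hermite degrees accessible. The lifting inequality, together with aggregation over degrees, controls the effect of misspecification.

The result is theoretical: the exponents in our bounds are large, and we have not implemented the procedure. As in the question we address, the neurons have no bias terms. We do not know whether the guarantee (11) can be attained in polynomial time by an estimator that itself belongs to $\mathcal N_+$.

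## Appendix A. Proofs for Section 2

**Proof of Lemma 1.** Let $R^{(0)}=R$. Given $R^{(i-1)}\in\mathcal B_{i-1}\otimes V^{\otimes(t-i+1)}$, unfold it into a matrix whose rows correspond to the first $i$ indices. Let $\mathcal B_i\subseteq\mathcal B_{i-1}\otimes V$ be the span of the left singular vectors with singular value above $\xi/t$. Let $P_i$ be the projection onto $\mathcal B_i$, and put $R^{(i)}=(P_i\otimes I)R^{(i-1)}$.

Norms do not increase, so $\dim\mathcal B_i\le t^2\|R\|^2/\xi^2$. The unfolding of $R^{(i-1)}-R^{(i)}$ has operator norm at most $\xi/t$, while that of $u^{\otimes t}$ is an outer product of unit vectors. Hence $\|R^{(i-1)}-R^{(i)}\|_{\rm pr}\le\xi/t$. The ranges of the projections $P_i\otimes I$ decrease, so $R^{(t)}=P_tR$. Summing over $i$ completes the proof. $\square$

**Proof of Lemma 2.** Normalizing $R$ only increases the correlation, so assume $\|R\|=1$. Expectations below are under independent standard Gaussian vectors. Since $\|R_i\|^2/\|R_{i-1}\|^2=g_i^\top\Sigma_ig_i$, the sequence drawn in Step 1 has density
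$$
\phi=\prod_{i=1}^tg_i^\top\Sigma_ig_i=\langle R,g_1\otimes\cdots\otimes g_t\rangle^2 .
$$
The function $\phi_v=\prod_i(v^\top g_i)^2$ is also a density, and
$$
\mathbb E\sqrt{\phi\phi_v}\ge\Big|\mathbb E\,\langle R,g_1\otimes\cdots\otimes g_t\rangle\prod_iv^\top g_i\Big|=|\langle R,v^{\otimes t}\rangle|\ge\alpha .
$$

Let $\lambda_i=\mathbb E_g\{(g^\top\Sigma_ig)^{1/2}|v^\top g|\}\in(0,1]$, which is a function of $g_1,\dots,g_{i-1}$. Integrating out $g_t,\dots,g_1$ in this order shows that $\mathbb E(\sqrt{\phi\phi_v}/\prod_i\lambda_i)=1$. The event $\Omega=\{\prod_i\lambda_i>\alpha/2\}$ therefore satisfies $\mathbb E(\mathbf 1_{\Omega^c}\sqrt{\phi\phi_v})\le\alpha/2$. Consequently,
$$
\alpha/2\le\mathbb E(\mathbf 1_\Omega\sqrt{\phi\phi_v})\le\{\mathbb E(\mathbf 1_\Omega\phi)\}^{1/2}.
$$
Thus $\Omega$ has probability at least $\alpha^2/4$ in Step 1. On $\Omega$, some $i$ satisfies $1-\lambda_i\le-\log\lambda_i\le\log(2/\alpha)/t$.

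Fix this $i$, and write $\Xi=\Sigma_i-vv^\top$, $U=(g^\top\Sigma_ig)^{1/2}$ and $U'=|v^\top g|$. Then $\|U-U'\|_2^2=2(1-\lambda_i)$, and both $U$ and $U'$ have fourth moment at most $3$. Since $\operatorname{tr}\Xi=0$, Hölder's inequality gives, for every unit $w$,
$$
2|w^\top\Xi w|=\big|\mathbb E\{(U-U')(U+U')(w^\top g)^2\}\big|\le\{2(1-\lambda_i)\}^{1/2}\cdot2\cdot3^{1/4}\cdot105^{1/4}.
$$
Hence $\|\Xi\|_{\rm op}^2\le36(1-\lambda_i)$.

The leading eigenvalue $\mu$ of $\Sigma_i$ lies in $[1-\|\Xi\|_{\rm op},1]$, and $\mu(I-vv^\top)u_i=(I-vv^\top)\Xi u_i$. It follows that
$$
\|(I-vv^\top)u_i\|\le\|\Xi\|_{\rm op}+(1-\mu)\le2\|\Xi\|_{\rm op}.
$$
Squaring proves the lemma. $\square$

**Proof of Lemma 3.** The expression inside $\mathbb E_g$ is a product of $t$ matrices with entries affine in $g$. We expand it as a polynomial in $g$ and replace powers by Gaussian moments, which takes polynomial time. Next, $gu+(I-uu^\top)Z$ is standard Gaussian, so
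$$
\mathbb E\psi_S(x,Z)=\frac{\operatorname{Re}\mathbb E\langle A,\{D_u(x+\mathrm iZ)\}^{\otimes t}\rangle}{\sqrt{t!}}=\langle S,H_t(x)\rangle .
$$

For the second moment, rotate so that $u$ is the first coordinate vector. Write $\langle A,z^{\otimes t}\rangle=\sum_{|\nu|=t}c_\nu z^\nu$, so that $\sum_\nu\nu!\,c_\nu^2=t!\,\|\operatorname{sym}A\|^2$. Then $\sqrt{t!}\,\psi_S(X,Z)$ is the real part of
$$
\sum_\nu c_\nu\,\mathrm{He}_{\nu_1}(X_1)\prod_{j\ge2}\Big(\frac{X_j+\mathrm iZ_j}{\sqrt2}\Big)^{\nu_j}.
$$
Powers of a standard complex Gaussian variable are orthogonal, and the $r$th has squared norm $r!$ (Bargmann, 1961). The functions multiplying $c_\nu$ are therefore orthogonal, with squared norms $\nu!$. Hence $\mathbb E\psi_S^2\le\|\operatorname{sym}A\|^2\le1$. $\square$

**Proof of Lemma 4.** Put $\alpha=\zeta^2/N$. We first establish two properties of Steps 1 and 2 for a train with $\|R\|\le1$.

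First, any returned witness has rank at most $t^2/\rho^2$. Since $A'$ is an orthogonal projection of $D_u^{\otimes t}R$, the witness also satisfies
$$
\langle R,S\rangle=\langle D_u^{\otimes t}R,A'\rangle/\|A'\|=\|A'\|\ge\rho .
$$

Second, suppose $|\langle R,v^{\otimes t}\rangle|\ge\alpha$ for a unit $v$, and let $u$ be a direction satisfying the bound of Lemma 2. Then
$$
\|D_u^{-1}v\|^t=\{2-(u^\top v)^2\}^{t/2}\le(2/\alpha)^{72}.
$$
Testing against the direction of $D_u^{-1}v$ gives $\|D_u^{\otimes t}R\|_{\rm pr}\ge\alpha(\alpha/2)^{72}=2\rho$. By Lemma 1, $\|A'\|\ge\|A'\|_{\rm pr}\ge\rho$. So if $\|R\|_{\rm pr}\ge\alpha$, then $\lceil4\alpha^{-2}\log(1/\delta')\rceil$ repetitions return a witness, except with probability $\delta'$.

Now start with no witnesses, so that $G=I$. In each round, run the repeated search on every nonzero residual $GW_a$. If a witness is found, add one such witness and begin a new round; otherwise stop. Adding $S$ replaces $G$ by $G-GSS^\top G/(1+\langle S,GS\rangle)$. The nonnegative quantity $\sum_a\langle W_a,GW_a\rangle$, initially $N$, thus decreases by at least $\rho^2/2$. Hence $K\le2N/\rho^2$.

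By (3), every residual is a train of norm at most one and rank at most $m+Kt^2/\rho^2$, so the running time is polynomial. Take $\delta'=\delta/\{N(2N/\rho^2+1)\}$. With probability at least $1-\delta$, the final map then satisfies $\|GW_a\|_{\rm pr}\le\alpha$ for all $a$.

Let $W$ be the projection of $M_t$ onto $\mathcal L$. It is a combination of the $W_a$ with coefficients in $[-1,1]$, so $|\langle GW,M_t\rangle|\le N\alpha=\zeta^2$ by (2). Since $G^2\preceq G$,
$$
\|GM_t\|^2\le\langle GW,M_t\rangle+\langle M_t-W,GM_t\rangle\le\zeta^2+\operatorname{dist}(M_t,\mathcal L)\,\|GM_t\| .
$$
Solving this quadratic inequality proves the lemma. $\square$

**Proof of Lemma 5.** Let $P_i$ be the projection onto $\mathcal B_i$, with $P_i=0$ for $i>l$. For $i\ge1$, let $Q_i=P_{i-1}\otimes I-P_i$. This is an orthogonal projection on $V^{\otimes i}$ of rank at most $md$, and it vanishes for $i>l+1$. For each $r\ge0$, telescoping gives the identity
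$$
I=P_r+\sum_{i=1}^rQ_i\otimes I\quad\text{on }V^{\otimes r}. \tag{A.1}
$$
Apply (A.1) with $r=t$, then apply it to the trailing identity factors, and continue for $J$ rounds. With all indices positive, we obtain
$$
I=\sum_{j=0}^{J-1}\ \sum_{i_1+\dots+i_j\le t}Q_{i_1}\otimes\cdots\otimes Q_{i_j}\otimes P_{t-i_1-\dots-i_j}
+\sum_{i_1+\dots+i_J\le t}Q_{i_1}\otimes\cdots\otimes Q_{i_J}\otimes I. \tag{A.2}
$$
The terms are orthogonal projections that sum to the identity, so their ranges are mutually orthogonal.

Let $\mathcal L$ be the range of the double sum. That sum has at most $(l+1)^J$ nonzero terms, each of rank at most $(md)^J$. Tensor products of orthonormal bases of the factors give the required basis.

For a tuple $\mathbf i=(i_1,\dots,i_j)$ with sum $|\mathbf i|\le t$, define
$$
\omega(\mathbf i)=\|(Q_{i_1}\otimes\cdots\otimes Q_{i_j}\otimes I)M_t\|^2
=\iint(v^\top w)^{t-|\mathbf i|}\prod_{a=1}^j\langle v^{\otimes i_a},Q_{i_a}w^{\otimes i_a}\rangle\,d\pi(v)\,d\pi(w).
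$$
The first expression shows that $\omega\ge0$. The second shows that $\omega$ is invariant under permutations of the tuple. By (A.2), $\operatorname{dist}(M_t,\mathcal L)^2$ is the sum of $\omega$ over all $J$-tuples with sum at most $t$.

In such a tuple, at most $t/l\le J/2-1$ entries exceed $l$. So for at least a quarter of the ordered pairs of distinct positions, both entries are at most $l$. Averaging over these pairs and using permutation invariance gives the first inequality in
$$
\operatorname{dist}(M_t,\mathcal L)^2\le4\sum_{\mathbf i:\ i_1,i_2\le l}\omega(i_1,\dots,i_J)\le4\sum_{i_1,i_2\le l}\omega(i_1,i_2).
$$
The second holds because, for fixed $(i_1,i_2)$, the projections $Q_{i_3}\otimes\cdots\otimes Q_{i_J}\otimes I$ have mutually orthogonal ranges. This is (A.2) with $(t-i_1-i_2,J-2)$ in place of $(t,J)$.

Let $\beta(v,w)=\langle v^{\otimes l},(I-P_l)w^{\otimes l}\rangle$. By (A.1),
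$$
\beta(v,w)=\sum_{i\le l}\langle v^{\otimes i},Q_iw^{\otimes i}\rangle(v^\top w)^{l-i}.
$$
Since $t\ge2l$, $|v^\top w|\le1$ and $\pi$ is nonnegative,
$$
\sum_{i_1,i_2\le l}\omega(i_1,i_2)=\iint\beta^2\,(v^\top w)^{t-2l}\,d\pi\,d\pi\le\iint\beta^2\,d\pi\,d\pi=\|(I-P_l)^{\otimes2}M_{2l}\|^2 .
$$
The projection $(I-P_l)^{\otimes2}$ annihilates $\mathcal B_l\otimes V^{\otimes l}$, so the last norm is at most the distance from $M_{2l}$ to that space. $\square$

## Appendix B. Proofs for Section 4

**Proof of Theorem 2.** We have $\sum_iw_i=\sqrt{2\pi}\,\mathbb EY<3$. After dividing $Y$ and $\varepsilon$ by $3$, we may assume that $\pi=\sum_iw_i\delta_{v_i}$ belongs to $\mathcal M$. Put $w_*=\varepsilon/(4k)$ and $\alpha=w_*/4$. Let $t$ be the least positive even integer with $288\log(2/\alpha)/t\le\varepsilon^2/16$.

Run the procedure of Section 2.5 with $\gamma=1$ and accuracy $\varepsilon'=|a_t|w_*/2$. By Remark 3, $1/\varepsilon'$ is polynomial in $k/\varepsilon$. By (5), $t<T$. All the tensors $E_s$ vanish, so (9) and (10) give
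$$
\|\hat F_t-a_tM_t\|\le6\zeta\sqrt T\le\varepsilon',
$$
except with probability $\varepsilon'$. Thus $R=\hat F_t/(2a_t)$ has norm at most one. As $t$ is even, $\langle M_t,v_i^{\otimes t}\rangle\ge w_i$. Hence $\langle R,v_i^{\otimes t}\rangle\ge\alpha$ whenever $w_i\ge w_*$.

Repeat Step 1 on $R$ a total of $\lceil4\alpha^{-2}\log(4k/\varepsilon)\rceil$ times. Let $\mathcal U$ contain all recorded directions and their negatives. Recall that $\min_\pm\|u\pm v\|^2\le2\{1-(u^\top v)^2\}$ for unit vectors. By Lemma 2, except with probability $\varepsilon/4$, every $v_i$ with $w_i\ge w_*$ is within $\varepsilon/4$ of $\mathcal U$.

Write $\sigma_u(x)=(u^\top x)_+$, so that $\|\sigma_u-\sigma_v\|_2\le\|u-v\|$. Moving the neurons with $w_i\ge w_*$ to $\mathcal U$ and deleting the others changes $f_0$ by at most $\varepsilon/2$. Therefore the convex hull of $\{0\}\cup\{\sigma_u:u\in\mathcal U\}$ contains a function within $\varepsilon/2$ of $f_0$.

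On a new batch of polynomial size, estimate all $\mathbb E\{Y\sigma_u(X)\}$ and $\mathbb E\{\sigma_u(X)\sigma_{u'}(X)\}$ by sample means. By Chebyshev's inequality, all errors are at most $\varepsilon^2/16$, except with probability $\varepsilon/4$. The empirical version of $\|f\|_2^2-2\mathbb E\{Yf(X)\}$ is then within $3\varepsilon^2/16$ of its population value throughout the hull. It is a convex quadratic function on a simplex, and can be minimized to accuracy $\varepsilon^2/4$ in polynomial time. The resulting $\hat f\in\mathcal N_+$ satisfies
$$
\|\hat f-f_0\|_2^2\le\varepsilon^2/4+3\varepsilon^2/8+\varepsilon^2/4<\varepsilon^2 .\qquad\square
$$

**Proof of Proposition 1.** Let $\sigma$ be the ReLU, and let $t$ be the largest integer with $\eta^2:=\sum_{s>t}a_s^2\ge2\gamma$. By Remark 3, $t\asymp\gamma^{-2/3}$. For a unit vector $v$, take
$$
Y=f_v(X)=\frac\lambda\eta\sum_{s>t}a_sh_s(v^\top X),
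$$
where $\lambda\in(0,1]$ is chosen so that $\mathbb EY^4\le1$. The series is a ReLU minus a polynomial, so such a $\lambda$ exists and depends only on $t$. Put $\varepsilon=\lambda\eta^2/4$.

We have $\|f_v\|_2=\lambda$, $\mathbb E(f_v\sigma_v)=\lambda\eta$ and $\|\sigma_v\|_2^2=1/2$. The distance from $f_v$ to the nonnegative multiples of $\sigma_v$ is therefore $\lambda(1-2\eta^2)^{1/2}\le\lambda(1-\eta^2)$. So (11) forces $\|\hat f-f_v\|_2\le\lambda(1-\eta^2/4)$. This implies $\hat f\ne0$ and
$$
|\mathbb E(f_v\hat f)|/\|\hat f\|_2\ge\lambda\eta/2\ge\tau . \tag{B.1}
$$

Let $v$ and $v'$ be independent and uniform on the sphere. Then $|\mathbb E_X(f_vf_{v'})|\le|v^\top v'|^t$. Bounding the operator norm of $\mathbb E_v(f_v\otimes f_v)$ by its Hilbert–Schmidt norm gives, for $\|\psi\|_2\le1$,
$$
\mathbb E_v\{\mathbb E_X(f_v\psi)\}^2\le\{\mathbb E(v^\top v')^{2t}\}^{1/2}\le(2t/d)^{t/2}.
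$$

Fix the internal randomness of the procedure, and consider the run in which every answer is zero. It determines $N$ queries and one output, which we normalize if it is nonzero. Except with probability $(N+1)\tau^{-2}(2t/d)^{t/2}$ over $v$, all these functions have absolute correlation below $\tau$ with $f_v$. In that case an oracle that answers zero whenever permitted produces this run, and (B.1) fails. Success with probability at least $1/2$ therefore requires $(N+1)\tau^{-2}(2t/d)^{t/2}\ge1/2$. $\square$

## References

Bach, F. (2017). Breaking the curse of dimensionality with convex neural networks. *Journal of Machine Learning Research*, 18.

Barak, B., Kelner, J. A. and Steurer, D. (2015). Dictionary learning and tensor decomposition via the sum-of-squares method. *STOC*.

Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform, Part I. *Communications on Pure and Applied Mathematics*, 14.

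Barron, A. R. (1993). Universal approximation bounds for superpositions of a sigmoidal function. *IEEE Transactions on Information Theory*, 39.

Chen, S., Klivans, A. R. and Meka, R. (2021). Learning deep ReLU networks is fixed-parameter tractable. *FOCS*.

Chen, S. and Narayanan, S. (2024). A faster and simpler algorithm for learning shallow networks. *COLT*.

Diakonikolas, I., Goel, S., Karmalkar, S., Klivans, A. R. and Soltanolkotabi, M. (2020a). Approximation schemes for ReLU regression. *COLT*.

Diakonikolas, I., Iakovidis, G., Kane, D. M. and Ren, L. (2025). Algorithms and SQ lower bounds for robustly learning real-valued multi-index models. *NeurIPS*.

Diakonikolas, I. and Kane, D. M. (2020). Small covers for near-zero sets of polynomials and learning latent variable models. *FOCS*.

Diakonikolas, I. and Kane, D. M. (2024). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

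Diakonikolas, I., Kane, D. M., Kontonis, V. and Zarifis, N. (2020b). Algorithms and SQ lower bounds for PAC learning one-hidden-layer ReLU networks. *COLT*.

Diakonikolas, I., Kane, D. M., Pittas, T. and Zarifis, N. (2021). The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. *COLT*.

Do, N. T. and Dao, Q. H. (2026). Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

Ferris, A. J. and Vidal, G. (2012). Perfect sampling with unitary tensor networks. *Physical Review B*, 85.

Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and applications. *Combinatorica*, 19.

Ge, R., Lee, J. D. and Ma, T. (2018). Learning one-hidden-layer neural networks with landscape design. *ICLR*.

Hu, X. and Lin, Z. (2026). Neural Wasserstein two-sample tests. arXiv:2601.21732.

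Jacod, J. and Shiryaev, A. N. (2003). *Limit Theorems for Stochastic Processes*, 2nd ed. Springer.

Landau, Z., Vazirani, U. and Vidick, T. (2015). A polynomial time algorithm for the ground state of one-dimensional gapped local Hamiltonians. *Nature Physics*, 11.

Li, S., Zadik, I. and Zampetakis, M. (2025). On the hardness of learning one hidden layer neural networks. *ALT*.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.

Oseledets, I. V. (2011). Tensor-train decomposition. *SIAM Journal on Scientific Computing*, 33.

Renner, R. (2007). Symmetry of large physical systems implies independence of subsystems. *Nature Physics*, 3.
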